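\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bb}{\mathbf b}
\newcommand{\BL}{\mathrm{BL}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cost}{cost}

\title{Reconstructing chaotic dynamics from a noisy time series:\\
polynomial rates in polynomial time}
\author{Claude}
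\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A chaotic orbit measured with Gaussian errors cannot be denoised, and
general-purpose deconvolution recovers its distribution only at a logarithmic
rate. We prove that uniformly hyperbolic dynamics can nevertheless be
reconstructed nonparametrically, with polynomially many samples and operations,
at every fixed noise level $\sigma$. We begin with a convergence theorem for
equidistributing signals with exponentially expansive support. Its estimator is
an explicit product of moment matrices and fits no dynamical model. This gives
a Takens theorem for noisy data: from $n$ scalar observations, the
reconstructed attractor, its dynamics and its invariant measure are recovered
at a polynomial rate in $O(n^{3/2})$ operations. For $C^k$ Anosov and expanding
maps of a torus, a polynomial-time sieve refinement attains the rate
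$n^{-k/(2k+C(1+\sigma^2))}$. A minimax lower bound shows that this rate is
optimal up to the value of $C$, which depends on neither $k$ nor $\sigma$.

The proofs rest on a degree reduction lemma for trigonometric polynomials on
expansive sets, and on stability estimates obtained from an ODE flow that
transports the orbits of one map to those of another.
\end{abstract}

\tableofcontents

\section{Introduction}

The basic task of nonlinear time series analysis is to recover a deterministic
system from measurements of one of its orbits. The standard model is
\begin{equation}\label{eq:model}
 X_j=h(\Phi^jZ),\qquad Y_j=X_j+\sigma\varepsilon_j,\qquad j=1,\dots,n,
\end{equation}
where the map $\Phi$, the observable $h$ and the initial state $Z$ are unknown,
and the $\varepsilon_j$ are independent standard Gaussian variables. If
$\sigma=0$, Takens' theorem \cite{Tak} shows that the delay vectors
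$(X_j,\dots,X_{j+p-1})$ generically trace out a copy of the dynamics. If
$\sigma>0$, they are blurred at scale $\sigma$ however long the series is.

Lalley \cite{Lal} proved that this blur cannot be removed: for hyperbolic
systems with Gaussian errors, the $X_j$ cannot be estimated consistently.
Lalley and Nobel \cite{LN} then asked whether objects such as the map and its
invariant measure can still be estimated. The survey \cite[Section 7]{MMP}
repeats the question and asks for finite-sample error bounds. McGoff,
Mukherjee, Nobel and Pillai \cite{MMNP} proved that maximum likelihood is
consistent in compact families. They give no rate, and leave the explicit
construction of an estimator open. One can instead deconvolve the law of a
block of observations, but the general theory then gives only powers of
$\log n$ \cite{Fan,FT}. The quantitative and constructive form of these
questions has thus remained open:
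\begin{quote}
\emph{At a fixed noise level, can an unknown chaotic system be reconstructed to
accuracy $\epsilon$ with sample size and running time polynomial in
$1/\epsilon$?}
\end{quote}
We show that it can, for uniformly hyperbolic systems in every dimension.

Our sieve refinement in Section \ref{sec:smooth} draws on the analysis of neural ODEs by Marzouk, Ren, Wang and
Zech \cite{MRWZ}. They parameterize a distribution by the dynamics generating
it. Stability of the flow and the change-of-variables formula then control the
distribution through the $C^1$ norm of the generator, and this permits
estimation over a sieve of generators. Their Gr\"onwall constants grow
exponentially with the time horizon, which is too fast for our problem. We
therefore use a different flow, which acts on whole orbit
segments while the map is deformed. Its constants grow only polynomially.

\subsection{Results and contributions}

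Section \ref{sec:general} treats general signals whose coarse itinerary over a
time window determines the central value with exponential accuracy. Theorem
\ref{thm:general} recovers their finite-dimensional distributions at rate
$n^{-c/(1+\sigma^2)}$ in $O(n^{3/2})$ operations. The doubling map of the
circle explains why a polynomial rate is possible. If $\xi=\sum_ja_j2^j$ with
digits $a_j\in\{0,1\}$, then
\[
 e^{2\pi i\xi X_0}=\prod_j e^{2\pi ia_jX_j}.
\]
Noise damps the left-hand side by $e^{-2\pi^2\sigma^2\xi^2}$, but damps the
right-hand side only by a power of $\xi$. Lemma \ref{lem:degree} gives an
approximate identity of this kind on every exponentially expansive set. The
identity depends on the unknown dynamics, but our estimator needs only its
existence.

Section \ref{sec:takens} applies this result to the scalar model
\eqref{eq:model}. Theorem \ref{thm:takens} recovers the delay reconstruction of
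a hyperbolic attractor, the dynamics on it and its invariant measure, with the
same rate and running time.

Section \ref{sec:smooth} treats fully observed $C^k$ Anosov and expanding maps.
Theorem \ref{thm:upper} gives a polynomial-time sieve estimator with rate
$n^{-k/(2k+C(1+\sigma^2))}$. In particular, $C^\infty$ systems can be learned
at rate $n^{-1/2+\epsilon}$ for every $\epsilon>0$ and every $\sigma$. Theorem
\ref{thm:lower} gives a lower bound of the same form for all estimators. So the
problem is only mildly ill-posed, and its effective dimension has exact order
$1+\sigma^2$.

\subsection{Related work}

The closest results are the consistency theorems of \cite{MMNP}, their Bayesian
counterparts \cite{MMN}, and the consistent forecasting method of Steinwart and
Anghel \cite{SA}. Estimation of the invariant density under known or small
noise is studied in \cite{BBG}, and the effect of noise on delay coordinates in
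\cite{CEFG}. None of these gives a polynomial nonparametric rate under Gaussian
errors of fixed size, or an efficient algorithm attaining one.

Several of our tools have classical ancestors. Compressing a multiplication
operator to a space of polynomials underlies Gauss quadrature \cite{GW}, the
matrix pencil method \cite{HS} and flat extensions of moment matrices
\cite{CF}. Related matrix products occur in spectral learning of hidden Markov
models \cite{HKZ}. Exact recovery in these works relies on finitely many atoms
or states, and our degree reduction lemma takes the place of that assumption.

Differentiability of physical measures with respect to the map is the subject
of linear response theory \cite{Rue}; see \cite{NT} for divergence formulas.
The velocity field of our flow is the least squares shadowing direction of
\cite{WHB}. Following a global initializer by a locally convergent iteration is
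a familiar strategy in nonlinear statistical inverse problems \cite{NW,Wan}.
The lower bound uses a Gilbert--Varshamov counting argument and a ratio
recursion in the style of Dobrushin \cite{Dob}.

\section{General expansive signals}\label{sec:general}

This section proves a convergence theorem that refers only to the law of the
signal. Sections \ref{sec:takens} and \ref{sec:smooth} verify its assumptions
for dynamical systems.

\subsection{Notation}

Let $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. We write $|\cdot|$ for the maximum norm
and for the distance it induces on a torus, and $\|\cdot\|$ for Euclidean and
operator norms. The norm $\|F\|_{C^i}$ is the largest supremum norm of a
partial derivative of order at most $i$. We denote Hausdorff distance by $d_H$.
For a signed measure $\nu$, let $\|\nu\|_{\BL}$ be the supremum of $|\nu(G)|$
over $1$-Lipschitz functions $G$ with $|G|\le1$.

The degree of a trigonometric polynomial always means its largest degree in a
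single scalar variable. The product Jackson kernel $J_N$ is an even,
nonnegative trigonometric polynomial of degree at most $N$, with $\int J_N=1$
and $\int|x|J_N(x)\,dx\le C/N$.

For $x\in(\T^d)^\Z$ and finitely supported $a:\Z\to\Z^d$, put
$e_a(x)=e(\sum_ja_j\cdot x_j)$. Define
\[
 \cA_{m,K}=\{a:\ |a_j|\le K\text{ for all }j,\ a_j=0\text{ for }|j|>m\},
 \qquad \cP_{m,K}=\operatorname{span}\{e_a:a\in\cA_{m,K}\}.
\]
Thus $\#\cA_{m,K}=(2K+1)^{d(2m+1)}$. For $\Omega\subset(\T^d)^\Z$, let
$[F]_\Omega$ be the supremum over $\Omega$ of the moduli of $F$ and of all its
first partial derivatives. In contrast, $\|F\|_\infty$ is a supremum over the
whole space.

Running times count real arithmetic operations, comparisons and evaluations of
elementary functions.

\subsection{Deconvolution via moment matrices}

Let $(X_j)$ be a random sequence in $\T^d$, independent of the errors. We
observe
\begin{equation}\label{eq:obs}
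 Y_j=X_j+\sigma\varepsilon_j \pmod 1,\qquad j=1,\dots,n,
\end{equation}
where $\sigma>0$ is known. A bounded Euclidean signal takes this form after
rescaling and reducing the data modulo one.

\begin{definition}
A shift-invariant set $\Omega\subset(\T^d)^\Z$ is
\emph{$(R,\vartheta)$-expansive}, where $R\ge2$ and $0<\vartheta<1$, if for all
$x,x'\in\Omega$ and $\ell\ge0$,
\[
 \max_{|j|\le\ell}|x_j-x_j'|\le 1/R\quad\Longrightarrow\quad
 |x_0-x_0'|\le R\vartheta^\ell .
\]
\end{definition}

\begin{assumption}\label{ass:signal}
There is a probability measure $\mu$ carried by an $(R,\vartheta)$-expansive
set such that, for all $m,Q\ge1$, $n\ge4m$ and $a\in\cA_{m,Q}$,
\begin{equation}\label{eq:equi}
 \E\Big|\frac1{n-2m}\sum_{j=m+1}^{n-m}e_a(X_{j+\cdot})-\mu(e_a)\Big|^2
 \le\frac{R^mQ^2}{n}.
\end{equation}
\end{assumption}

Fix $p\ge1$. We estimate the law $\mu_p$ of $(x_0,\dots,x_p)$ under $\mu$. The
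estimator has integer parameters $K$, $N$, $m\ge p$ and a ridge parameter
$0<\lambda\le1$. It uses the data through the moments
\begin{equation}\label{eq:moments}
 \hat\mu_a=\frac{e^{2\pi^2\sigma^2\|a\|^2}}{n-2m}
 \sum_{j=m+1}^{n-m}e_a(Y_{j+\cdot}),\qquad a\in\cA_{m,2K+1}.
\end{equation}
A \emph{unit frequency} is a sequence $u$ supported in $\{0,\dots,p\}$ whose
only nonzero scalar entry is $\pm1$. When $u$ is a unit frequency or zero, set
\[
 \hat M^u=(\hat\mu_{b-a+u})_{a,b\in\cA_{m,K}}.
\]
For each nonzero $\xi\in\Z^{d(p+1)}$, fix a shortest representation
$\xi=u_1+\dots+u_s$ by unit frequencies. Let $\tilde\mu_\xi$ be the projection
onto the closed unit disc of the matrix entry
\begin{equation}\label{eq:product}
 \Big[\hat M^{u_s}(\hat M^0+\lambda I)^{-1}\hat M^{u_{s-1}}\cdots
 (\hat M^0+\lambda I)^{-1}\hat M^{u_1}\Big]_{0,0}.
\end{equation}
If the inverse does not exist, take $\tilde\mu_\xi=0$. With $\tilde\mu_0=1$,
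the estimator of $\mu_p$ is the signed density
\[
 \tilde\rho(x)=\operatorname{Re}\sum_{|\xi|\le N}
 \widehat{J_N}(\xi)\,\tilde\mu_\xi\,e(-\xi\cdot x).
\]
The parameter $K$ will stay fixed while $N$ grows like a power of $n$.

\subsection{Main convergence result}

\begin{theorem}[Deconvolution of expansive signals]\label{thm:general}
Let Assumption \ref{ass:signal} hold. There is $c>0$, depending only on
$d,p,R,\vartheta$, such that the following holds with $\eta=c/(1+\sigma^2)$ for
all $n\ge n_0(d,p,R,\vartheta,\sigma)$.
\begin{enumerate}
\item For a choice of parameters depending only on $n,d,p,R,\vartheta,\sigma$,
 we have $\E\|\tilde\rho-\mu_p\|_{\BL}\le n^{-\eta}$.
\item Let $\Gamma$ be the support of $\mu_p$, and suppose that
 \begin{equation}\label{eq:mass}
  \mu_p(B(z,r))\ge R^{-1}r^R\qquad\text{for }z\in\Gamma,\ 0<r\le1.
 \end{equation}
 Then there is a finite set $\hat\Gamma$, computed from $\tilde\rho$, such that
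 $d_H(\hat\Gamma,\Gamma)\le n^{-\eta}$ with probability at least $1-n^{-\eta}$.
\end{enumerate}
Both estimators are computed in $O(n^{3/2})$ operations.
\end{theorem}

\begin{remark}[Role of the assumptions]
Independent signals satisfy \eqref{eq:equi}, and for them Gaussian
deconvolution has logarithmic minimax rates \cite{Fan}. The gain is therefore
due to expansiveness. Gaussianity is used only in the factor in
\eqref{eq:moments}. The same proof gives a polynomial rate for any known error
law whose Fourier coefficients of degree at most $2K+1$ do not vanish.
\end{remark}

\subsection{Proof of Theorem \ref{thm:general}}

The main ingredient exchanges high degree in a few variables for bounded degree
in many. It is proved in Appendix \ref{app:degree}. The control of derivatives
will be needed only in Section \ref{sec:smooth}.

\begin{lemma}[Degree reduction]\label{lem:degree}
There are $K\in\mathbb N$ and $c,C>0$, depending only on $d,R,\vartheta$, with
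the following property. Let $\Omega$ be $(R,\vartheta)$-expansive, and let $G$
be a trigonometric polynomial in $x_0,\dots,x_p$ of degree at most $N$, where
$N\ge1$. For every $m\ge1$ there is $F\in\cP_{m,K}$ such that
\[
 \|F\|_\infty\le2(2N)^{3(p+1)}\|G\|_\infty,\qquad
 [F-G]_\Omega\le Ce^{-cm}(2N)^{3(p+1)}\|G\|_\infty .
\]
\end{lemma}

Take $K$ from this lemma. Below, $c$ and $C$ depend only on $d,p,R,\vartheta$.

\medskip\noindent\textbf{Step 1: Sampling error.}
Condition on the signal. The $j$-th summand in \eqref{eq:moments}, multiplied
by the exponential factor, has mean $e_a(X_{j+\cdot})$ and modulus at most
$e^{C\sigma^2m}$. Summands more than $2m$ apart are independent. Together with
\eqref{eq:equi}, this gives
\begin{equation}\label{eq:mse}
 \E|\hat\mu_a-\mu(e_a)|^2\le e^{C(1+\sigma^2)m}/n .
\end{equation}
Let $M^u=(\mu(e_{b-a+u}))_{a,b}$ and $\delta=\max_u\|\hat M^u-M^u\|$. Summing
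over all entries yields $\E\delta\le e^{C(1+\sigma^2)m}n^{-1/2}$.

\medskip\noindent\textbf{Step 2: Approximation error.}
Define $V:\mathbb C^{\cA_{m,K}}\to L^2(\mu)$ by $Vz=\sum_az_ae_a$, and let
$Z_u$ be the unitary operator of multiplication by $e_u$. Then $M^u=V^*Z_uV$.
The operator $P=V(M^0+\lambda I)^{-1}V^*$ satisfies $0\le P\le I$. With the
exact matrices in place of the estimated ones, \eqref{eq:product} equals
\begin{equation}\label{eq:exact}
 \langle Z_{u_s}PZ_{u_{s-1}}\cdots PZ_{u_1}1,1\rangle_{L^2(\mu)}.
\end{equation}
Deleting all factors $P$ gives $\mu(e_\xi)$. Delete them one at a time,
starting from the right. Since all factors are contractions, \eqref{eq:exact}
differs from $\mu(e_\xi)$ by at most
\[
 \sum_{i<s}\|(I-P)G_i\|_{L^2(\mu)},\qquad G_i=e_{u_1+\dots+u_i}.
\]
Let $|\xi|\le N$. Then $s\le CN$ and each $G_i$ has degree at most $N$. Let $F$
be given by Lemma \ref{lem:degree} for $G_i$, and let $z$ be its coefficient
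vector. Parseval's identity for Haar measure gives $\|z\|\le\|F\|_\infty$.
Moreover, $(I-P)V=\lambda V(M^0+\lambda I)^{-1}$ has norm at most
$\sup_{t\ge0}\lambda\sqrt t/(t+\lambda)\le\sqrt\lambda$. Hence
\[
 \|(I-P)G_i\|_{L^2(\mu)}\le[G_i-F]_\Omega+\sqrt\lambda\,\|F\|_\infty
 \le CN^{3(p+1)}(e^{-cm}+\sqrt\lambda).
\]

\medskip\noindent\textbf{Step 3: Stability of the matrix product.}
Put $W=(M^0+\lambda I)^{-1/2}$ and $\gamma=\delta/\lambda$, and suppose that
$s\gamma\le1/2$. Since $\|VW\|\le1$, each $WM^uW$ is a contraction. We also
have
\[
 \|W\hat M^uW-WM^uW\|\le\gamma,\qquad
 \big\|\big(W(\hat M^0+\lambda I)W\big)^{-1}-I\big\|\le2\gamma .
\]
After multiplication by $W$ on both sides, the matrix in \eqref{eq:product} is
thus a product of $2s-1$ factors. Each is within $2\gamma$ of its exact
counterpart, which is a contraction. The product has error at most
$(1+2\gamma)^{2s}-1\le Cs\gamma$. The column of $W^{-1}$ indexed by $0$ has
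squared norm $1+\lambda\le2$. So \eqref{eq:product} and \eqref{eq:exact} differ
by at most $Cs\gamma$.

Projection onto the disc cannot increase the distance to $\mu(e_\xi)$. If
$s\gamma>1/2$, that distance is at most $2\le4s\gamma$. In all cases,
\[
 \max_{|\xi|\le N}|\tilde\mu_\xi-\mu(e_\xi)|
 \le CN^{3p+4}\big(e^{-cm}+\sqrt\lambda+\delta/\lambda\big).
\]

\medskip\noindent\textbf{Step 4: Choice of parameters.}
Since $\|J_N*\mu_p-\mu_p\|_{\BL}\le C/N$, we obtain
\[
 \E\|\tilde\rho-\mu_p\|_{\BL}\le \frac CN+
 CN^{C}\Big(e^{-cm}+\sqrt\lambda+\frac{e^{C(1+\sigma^2)m}}{\lambda\sqrt n}\Big).
\]
Take $\lambda=n^{-1/4}$ and $m=\lfloor\kappa\log n/(1+\sigma^2)\rfloor$, with
$\kappa$ so small that the last fraction is at most $n^{-1/8}$. Then take
$N=\lceil n^{\eta_1}\rceil$ with $\eta_1=\kappa'/(1+\sigma^2)$. If $\kappa'$ is
small enough, the right-hand side is at most $Cn^{-\eta_1}$. This proves part 1
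for any $\eta<\eta_1$.

\medskip\noindent\textbf{Step 5: The support and the running time.}
Define $r$ by $r^{R+3}=n^{-\eta_1/2}$. By Markov's inequality,
$\|\tilde\rho-\mu_p\|_{\BL}\le r^{R+3}$ with probability at least
$1-Cn^{-\eta_1/2}$. Consider the $C$-Lipschitz functions
\[
 \psi_z(x)=r\prod_{i=1}^{d(p+1)}\big(1-|x^i-z^i|/r\big)_+ .
\]
Let $\hat\Gamma$ consist of the points $z$ of the grid of mesh
$1/\lceil2/r\rceil$ for which $\int\psi_z\tilde\rho\ge r^{R+2}$. If
$\operatorname{dist}(z,\Gamma)>r$, then $\mu_p(\psi_z)=0$. If
$\operatorname{dist}(z,\Gamma)\le r/2$, then $\mu_p(\psi_z)\ge cr^{R+1}$ by
\eqref{eq:mass}. For large $n$, on the event above, grid points of the first
kind are rejected and those of the second kind are kept. Hence
$d_H(\hat\Gamma,\Gamma)\le r$, and part 2 follows after decreasing $\eta$.

The moments cost $ne^{Cm}$ operations. The Fourier coefficients of $\psi_z$ are
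explicit, so all remaining steps cost $CN^Ce^{Cm}$. The total is $O(n^{3/2})$
if $\kappa$ and $\kappa'$ are small. \qed

\section{Results for delay reconstructions}\label{sec:takens}

We return to \eqref{eq:model}. Let $\Lambda$ be a topologically mixing basic
set of a $C^2$ Axiom A diffeomorphism $\Phi$ of a compact manifold. Let $Z$
have law $\nu$, the equilibrium state of a H\"older potential on $\Lambda$. The
main example is a hyperbolic attractor with its Sinai--Ruelle--Bowen (SRB)
measure. Let $h$ be Lipschitz, with units chosen so that $|h|\le1/4$.

\begin{assumption}\label{ass:takens}
The delay map $H=(h,h\circ\Phi,\dots,h\circ\Phi^{p-1})$ is bi-Lipschitz on
$\Lambda$.
\end{assumption}

By Takens' theorem \cite{Tak}, this holds for generic $C^2$ pairs $(\Phi,h)$
when $p$ exceeds twice the dimension of the manifold. Define the Lipschitz
function $\Psi:H(\Lambda)\to\R$ by $\Psi\circ H=h\circ\Phi^p$. Then $H$
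conjugates $\Phi|_\Lambda$ to the map
$y=(y_0,\dots,y_{p-1})\mapsto(y_1,\dots,y_{p-1},\Psi(y))$.

\begin{theorem}[Takens reconstruction from noisy data]\label{thm:takens}
Under Assumption \ref{ass:takens} there is $c>0$, independent of $\sigma$, such
that the following holds with $\eta=c/(1+\sigma^2)$. There are estimators
$\hat\Lambda$, $\hat\Psi$ and $\hat\nu$, computed from $Y_1,\dots,Y_n$ in
$O(n^{3/2})$ operations, such that for all large $n$
\[
 d_H\big(\hat\Lambda,H(\Lambda)\big)+\sup_{H(\Lambda)}|\hat\Psi-\Psi|
 +\|\hat\nu-H_\sharp\nu\|_{\BL}\le n^{-\eta}
\]
with probability at least $1-n^{-\eta}$. Besides the data, the estimators use
only $p$, $\sigma$ and constants $R,\vartheta$ for which Assumption
\ref{ass:signal} and \eqref{eq:mass} hold.
\end{theorem}

\begin{proof}
We use three facts from \cite[Chapters 1 and 4]{Bow}.
\begin{enumerate}
\item[(a)] There are $\epsilon>0$ and $\alpha<1$ such that two orbits in
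 $\Lambda$ that are $\epsilon$-close at all times $|j|\le\ell$ are
 $C\alpha^\ell$-close at time zero.
\item[(b)] Under $\nu$, the correlations of two Lipschitz functions decay
 exponentially, with a constant proportional to the product of their Lipschitz
 norms.
\item[(c)] Every point of $\Lambda$ lies in the image of a Markov cylinder of
 length $2\ell+1$, with diameter at most $C\alpha^\ell$ and mass at least
 $e^{-C(\ell+1)}$.
\end{enumerate}
Let $\mu$ be the law of $(h(\Phi^jZ))_{j\in\Z}$. On $[-1/4,1/4]$, the distances
of $\R$ and $\T$ agree. If two signals are $1/R$-close for $|j|\le\ell$, then
by Assumption \ref{ass:takens} the underlying orbits are $C/R$-close for
$|j|\le\ell-p$. So (a) gives expansiveness for large $R$.

For $a\in\cA_{m,Q}$, the variable $e_a(X_{j+\cdot})$ is a function of
$\Phi^jZ$ with Lipschitz norm at most $C^mQ$. So (b) gives \eqref{eq:equi}.
Finally, $\Gamma$ is the graph of $\Psi$, and (c) gives \eqref{eq:mass} after
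enlarging $R$.

Apply Theorem \ref{thm:general}. Let $\hat\nu$ and $\hat\Lambda$ be the
projections of $\tilde\rho$ and $\hat\Gamma$ to the first $p$ coordinates. Let
$\hat\Psi(y)$ be the last coordinate of a point of $\hat\Gamma$ whose
projection is nearest to $y$. Suppose that $d_H(\hat\Gamma,\Gamma)\le r$ and
$y\in H(\Lambda)$. The selected point is within $r$ of some $(y',\Psi(y'))$,
and $|y-y'|\le2r$. Hence $|\hat\Psi(y)-\Psi(y)|\le Cr$. Markov's inequality
handles $\hat\nu$, and the claim follows after decreasing $c$.
\end{proof}

\section{Results for $C^k$ hyperbolic maps}\label{sec:smooth}

We now observe the full state and use smoothness to improve the exponent. Let
$T$ be an expanding map or an Anosov diffeomorphism of $\T^d$, with SRB measure
$\nu_T$. Let $P^s$ and $P^u$ be the projections of its invariant splitting,
with $P^s=0$ in the expanding case. The data are \eqref{eq:obs} with
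$X_j=T^jX_0$ and $X_0\sim\nu_T$. We denote their law by $P_T^n$.

\begin{definition}\label{def:class}
The class $\cH(R,\vartheta)$ consists of such maps $T$ of class $C^3$ with the
following properties, for all $j\ge0$, $x\in\T^d$ and $0<r\le1$.
\begin{enumerate}
\item[(i)] $\|DT\|_{C^2}\le R$ and $\|(DT)^{-1}\|\le R$. Moreover,
 $\|DT^jP^s\|\le R\vartheta^j$ and $\|(DT^j)^{-1}P^u\|\le R\vartheta^j$.
\item[(ii)] $\nu_T(B(x,r))\ge R^{-1}r^R$.
\item[(iii)] If $\nu$ is $\nu_T$ or Lebesgue measure, and
 $\varphi,\psi\in C^1$, then
 \[
  \big|\nu(\psi\cdot\varphi\circ T^j)-\nu(\psi)\nu_T(\varphi)\big|
  \le R\vartheta^j\|\varphi\|_{C^1}\|\psi\|_{C^1}.
 \]
\end{enumerate}
For an integer $k\ge3$, let
$\cH_k(B)=\{T\in\cH(R,\vartheta):\|DT\|_{C^{k-1}}\le B\}$.
\end{definition}

These conditions only name constants. Every $C^3$ expanding map or Anosov
diffeomorphism of $\T^d$ is topologically mixing (see \cite{Man} for the
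latter) and satisfies (i)--(iii) for some $R$ and $\vartheta$
\cite{Bow,BL,Via}.

\subsection{Main statistical convergence results}

\begin{theorem}[Polynomial-time upper bound]\label{thm:upper}
There is $C_*$, depending only on $d,R,\vartheta$, such that for all $k\ge3$,
$B>0$ and $\sigma>0$ there is an estimator $\hat T$, computed in $O(n^{C_*})$
operations, with
\[
 \lim_{n\to\infty}\ \sup_{T\in\cH_k(B)}
 P_T^n\Big(\|\hat T-T\|_\infty>n^{-\frac{k}{2k+C_*(1+\sigma^2)}}\Big)=0 .
\]
\end{theorem}

\begin{theorem}[Minimax lower bound]\label{thm:lower}
Let $\vartheta\ge1/2$, $B\ge3$ and $R\ge R_0(d)$. For all $k\ge3$ and
$\sigma>0$ there is $c>0$ such that
\[
 \liminf_{n\to\infty}\ \inf_{\hat T}\ \sup_{T\in\cH_k(B)}
 P_T^n\Big(\|\hat T-T\|_\infty\ge c\,n^{-\frac{k}{2k+(1+\sigma^2)/4}}\Big)
 \ge\frac14 ,
\]
where the infimum is over all estimators.
\end{theorem}

Theorem \ref{thm:lower} is proved in Appendix \ref{app:lower}. The rest of this
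section proves Theorem \ref{thm:upper}. We denote the true map by $T_0$. Unless
stated otherwise, constants depend only on $d,R,\vartheta$.

\subsection{Analytical estimates for the law of an orbit}

The three lemmas below are proved in Appendix \ref{app:smooth}. Let $\Omega_T$
be the set of two-sided orbits of $T$. For $L\ge1$, let $\mu_T^L$ be the law of
the orbit segment $(x_{-L},\dots,x_L)$ when $x_{-L}$ is uniform. It is carried
by the zero set of
\[
 E_T(x)=\big(x_{j+1}-T(x_j)\big)_{-L\le j<L}.
\]

\begin{lemma}\label{lem:hyp}
There are $R'$ and $\epsilon_0,c>0$ such that, for every
$T_0\in\cH(R,\vartheta)$, the set $\Omega_{T_0}$ is
$(R',\sqrt\vartheta)$-expansive. Moreover, for every $L$ and every $T$ in
\[
 \cU=\{T_0+f:\ f\in C^3(\T^d,\R^d),\ \|f\|_{C^3}<\epsilon_0\},
\]
we have $DE_T\,DE_T^\top\ge cI$ on $\{E_T=0\}$.
\end{lemma}

For $T\in\cU$ and $g\in C^3(\T^d,\R^d)$, we can therefore define the velocity
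field
\begin{equation}\label{eq:velocity}
 v_{T,g}(x)=DE_T^\top\big(DE_T\,DE_T^\top\big)^{-1}\big(g(x_j)\big)_{-L\le j<L}
\end{equation}
near $\{E_T=0\}$. Along the ODE $dx/ds=v_{T+sg,g}(x)$, the quantity
$E_{T+sg}(x)$ is constant. Its flow thus transports orbits of $T$ to orbits of
$T+sg$. The change-of-variables formula for this flow gives our counterpart of
the stability estimates in \cite{MRWZ}. Write
$D\mu^L_T(F)[g]=\frac d{ds}\mu^L_{T+sg}(F)|_{s=0}$.

\begin{lemma}[Stability]\label{lem:flow}
For $T,T'\in\cU$, $g\in C^3(\T^d,\R^d)$ and every $C^2$ function $F$ of
$x_{-L},\dots,x_L$,
\begin{align}
 D\mu_T^L(F)[g]&=\mu_T^L\big(\dv(Fv_{T,g})\big),\label{eq:response}\\
 |D\mu_T^L(F)[g]|&\le CL^2\,[F]_{\Omega_T}\|g\|_{C^1},\label{eq:first}\\
 |D\mu_T^L(F)[g]-D\mu_{T'}^L(F)[g]|
 &\le CL^4\|F\|_{C^2}\|g\|_{C^2}\|T-T'\|_{C^2}.\label{eq:second}
\end{align}
\end{lemma}

We will take $L$ of order $\log n$, so these factors are logarithmic.
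Differentiating the iterates of $T$ directly would give a factor $e^{CL}$,
which is a power of $n$.

Let $K$ be given by Lemma \ref{lem:degree} for $(R',\sqrt\vartheta)$. Define
the moment map
\[
 \cM(T)=\big(\mu_T^L(e_a)\big)_{a\in\cA_{m,K}},\qquad m\le L,
\]
and regard its values as real vectors. Lemmas \ref{lem:degree} and
\ref{lem:flow} together show that $\cM$ is well conditioned on trigonometric
sieves.

\begin{lemma}[Conditioning]\label{lem:cond}
There are $C_1,C_2$ with the following property. Suppose that $N\ge C_2$,
\[
 m=\lceil C_1\log N\rceil\le L\le N,\qquad \vartheta^L\le N^{-R-2}.
\]
Then $\|D\cM(T_0)[g]\|\ge N^{-C_2}\|g\|_\infty$ for every
$T_0\in\cH(R,\vartheta)$ and every trigonometric polynomial $g:\T^d\to\R^d$ of
degree at most $N$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:upper}}

We choose a constant $b\ge d+5$ in Step 2, and then $\beta=C_3(1+\sigma^2)$
with $C_3$ sufficiently large. Neither $b$ nor $C_3$ depends on $k$, $B$ or
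$\sigma$. All statements hold for $n\ge n_0(d,R,\vartheta,k,B,\sigma)$.

\medskip\noindent\textbf{Step 1: A pilot estimator.}
Let $\mu$ be the law of the stationary two-sided orbit of $T_0$. After changing
$R$ and $\vartheta$, the hypotheses of Theorem \ref{thm:general} hold with
$p=1$. Indeed, expansiveness follows from Lemma \ref{lem:hyp}, and
\eqref{eq:mass} from (ii). The bound \eqref{eq:equi} follows from (iii),
because $e_a(X_{j+\cdot})$ is a function of $X_{j-m}$ with $C^1$ norm at most
$C^mQ$.

The set $\Gamma$ is the graph of $T_0$. The nearest-point rule from the proof
of Theorem \ref{thm:takens} gives an estimator $\tilde T$ such that
\begin{equation}\label{eq:pilot}
 \|\tilde T-T_0\|_\infty\le n^{-c_1/(1+\sigma^2)}
\end{equation}
with probability tending to one, uniformly in $T_0$. If $k<10b$, this proves
the theorem, provided that $C_*\ge10b/c_1$. From now on let $k\ge10b$.

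\medskip\noindent\textbf{Step 2: The sieve.}
Set
\[
 N=\lfloor n^{1/(2k+\beta)}\rfloor,\qquad m=\lceil C_1\log N\rceil,\qquad
 L=\lceil\log n/\log(1/\vartheta)\rceil .
\]
For large $C_3$ and $n$, the hypotheses of Lemma \ref{lem:cond} hold. Write
$T_0(x)=Ax+f_0(x)$, with $A$ an integer matrix and $f_0$ periodic. Let $f_t$ be
the $\R^d$-valued trigonometric polynomial of degree at most $N$ with
coefficient vector $t$ in a real orthonormal basis, and let $T_t=A+f_t$. Then
\[
 \|t\|\le\sqrt d\,\|f_t\|_\infty,\qquad
 \|f_t\|_{C^3}\le CN^{3+d/2}\|t\|.
\]
Let $f_{t_*}$ be the Fourier truncation of $f_0$. The Fourier coefficients of
$f_0$ are $O(B|\xi|^{-k})$, so $\|T_{t_*}-T_0\|_{C^3}\le N^{d+4-k}$.

We regard $D\cM(T)$ as a linear map of the coefficient vector. Recall that
$\#\cA_{m,K}\le N^C$ and $L\le N$. By Lemmas \ref{lem:flow} and \ref{lem:cond},
we can choose $b$ so that the following holds. If $\|t-t_*\|\le2N^{-4b}$, then
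$T_t\in\cU$ and
\begin{equation}\label{eq:near}
 \|D\cM(T_t)-D\cM(T_0)\|\le N^b\big(\|t-t_*\|+N^{-k}\big).
\end{equation}
Furthermore,
\begin{equation}\label{eq:inj}
 \|D\cM(T_0)z\|\ge2N^{-b}\|z\|\quad\text{for all }z,\qquad
 \|\cM(T_{t_*})-\cM(T_0)\|\le N^{b-k}.
\end{equation}

\medskip\noindent\textbf{Step 3: Initialization.}
Evaluate $\tilde T$ on the grid of mesh $1/(2N+1)$ in $[0,1]^d$. Lift the value
at the origin to $\R^d$, and extend the lift from neighbor to neighbor, always
taking the nearest representative. On the event \eqref{eq:pilot}, this recovers
a lift of $T_0$ on the grid with the error in \eqref{eq:pilot}. Rounding the
differences between opposite faces recovers $A$. We normalize the integer
constant in $f_0$ according to this lift.

Subtract $Ax$, and let $f_{t_0}$ interpolate the resulting values at the grid
points in $[0,1)^d$. The discrete Parseval identity gives, for large $C_3$,
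\[
 \|t_0-t_*\|\le\sqrt d\,\big(N^{-c_1C_3}+N^{d+4-k}\big)\le N^{-4b}.
\]

\medskip\noindent\textbf{Step 4: Empirical and numerical moments.}
Let $\hat\cM=(\hat\mu_a)_{a\in\cA_{m,K}}$. Applying (iii) with Lebesgue
measure, $\psi=1$ and $j=L-m$ gives
\[
 |\mu^L_{T_0}(e_a)-\mu(e_a)|\le C^m\vartheta^{L-m}\le N^C/n .
\]
With \eqref{eq:mse}, it follows for large $C_3$ that
\[
 \E\|\hat\cM-\cM(T_0)\|\le N^{C(1+\sigma^2)}n^{-1/2}\le N^{-k-1}.
\]
Thus $\|\hat\cM-\cM(T_0)\|\le N^{-k}$ with probability at least $1-1/N$. We
work on the intersection of this event with \eqref{eq:pilot}.

For $T_t\in\cU$, each coordinate of $\cM(T_t)$ is an integral over $\T^d$ of an
explicit function with Lipschitz constant at most $C^L\le n^C$. A Riemann sum
with $n^{C'}$ nodes therefore gives a vector $\bar\cM(t)$ within $n^{-2}$ of
$\cM(T_t)$. Let $J$ be the matrix of difference quotients of $\bar\cM$ at $t_0$
with step $1/n$. By \eqref{eq:second},
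\[
 \|J-D\cM(T_{t_0})\|\le N^C/n\le N^{-3b}.
\]

\medskip\noindent\textbf{Step 5: The iteration.}
By \eqref{eq:near}, we have $\|J-D\cM(T_t)\|\le5N^{-3b}$ on the ball
$\|t-t_*\|\le N^{-4b}$, and $\|J-D\cM(T_0)\|\le3N^{-3b}$. By \eqref{eq:inj},
$J$ is injective and $J^+=(J^\top J)^{-1}J^\top$ has norm at most $N^b$. Apply
the Gauss--Newton method with frozen Jacobian to the criterion
$\|\hat\cM-\cM(T_t)\|^2$:
\[
 t_{i+1}=t_i+J^+\big(\hat\cM-\bar\cM(t_i)\big).
\]
If $t_i$ lies in the ball, then
\begin{align*}
 \|t_{i+1}-t_*\|
 &\le N^b\big\|J(t_i-t_*)-\cM(T_{t_i})+\cM(T_{t_*})\big\|
   +N^b\big(\|\hat\cM-\cM(T_{t_*})\|+n^{-2}\big)\\
 &\le\tfrac12\|t_i-t_*\|+3N^{2b-k}.
\end{align*}
Since $k\ge10b$, all iterates remain in the ball. Let $\hat T=T_{t_i}$ for
$i=\lceil\log_2n\rceil$. Then $\|t_i-t_*\|\le7N^{2b-k}$, and hence
$\|\hat T-T_0\|_\infty\le N^{3b-k}$. Finally,
\[
 \frac{k-3b}{2k+\beta}\ge\frac{k}{2k+12b+2\beta},
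\]
which gives the stated rate for large $C_*$. If some step is undefined, which
can happen only outside our event, we output an arbitrary map. Every step takes
$O(n^C)$ operations for all data. \qed

\section{Discussion and future work}

We have shown that uniformly hyperbolic dynamics can be reconstructed from one
noisy series with polynomial sample size and running time, even though the
orbit itself cannot be recovered. Several questions remain.

First, Theorems \ref{thm:upper} and \ref{thm:lower} determine the effective
dimension only up to a constant factor. We do not identify the exact minimax
exponent. Our exponents depend on the dimension and on the hyperbolicity
constants, and we have not optimized them.

Second, the nearly parametric rate is proved for fully observed maps whose SRB
measure has full support. For delay reconstructions and fractal attractors we
prove a polynomial rate, but no improvement with smoothness. That would require
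a version of Lemma \ref{lem:cond} modulo the perturbations that the data cannot
detect.

Third, expansiveness excludes neutral directions. In particular, our results do
not cover an autonomous flow sampled at a fixed lag. Step 2 of the proof of
Theorem \ref{thm:general} uses degree reduction only in $L^2(\mu)$, so the same
estimator may apply under weaker, measure-theoretic forms of hyperbolicity.

\appendix

\section{Remaining proof for Section \ref{sec:general}}\label{app:degree}

\begin{proof}[Proof of Lemma \ref{lem:degree}]
We repeatedly replace a variable of high degree by the value predicted from the
coarse itinerary around it. This raises the degrees of its neighbors, and a
weighted norm shows that the procedure converges.

\medskip\noindent\textbf{Step 1: Itineraries.}
Fix a finite smooth partition of unity $(\chi_b)$ on $\T^d$, with $\chi_b\ge0$
and supports of diameter at most $1/R$. A sequence $x$ \emph{follows} the word
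$\bb=(b_i)_{|i|\le\ell}$ if $x_i\in\operatorname{supp}\chi_{b_i}$ for all
$|i|\le\ell$. For $\ell\ge1$, let $\bb^-$ be $\bb$ without its two outer
letters.

If some $x\in\Omega$ follows $\bb$, choose one and put $u(\bb)=x_0$. Otherwise
put $u(\bb)=u(\bb^-)$, or $u(\bb)=0$ when $\ell=0$. Expansiveness gives
\begin{equation}\label{eq:nodes}
 |u(\bb)-u(\bb^-)|\le R\vartheta^{\ell-1}\quad\text{for all }\bb,\qquad
 |x_0-u(\bb)|\le R\vartheta^\ell\quad\text{if }x\in\Omega\text{ follows }\bb .
\end{equation}

Write $\chi_b=\sum_{s\ge s_0}\chi_{b,s}$. Here $\chi_{b,s_0}$ is the Fourier
partial sum of degree $s_0\ge1$, and for $s>s_0$ the term $\chi_{b,s}$ collects
the frequencies with $|\xi|=s$. Put $w_s=\|\sum_b|\chi_{b,s}|\|_\infty$. As
$s_0\to\infty$, smoothness gives $w_{s_0}\to1$ and
$\sum_{s>s_0}w_s(1+s)^3\to0$. We can thus fix $s_0$, and then $K_0\ge1$, so
that
\begin{equation}\label{eq:weights}
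 \sum_{s\ge s_0}w_s(1+s/K_0)^3\le\vartheta^{-1/4}.
\end{equation}

\medskip\noindent\textbf{Step 2: Atoms.}
An \emph{atom} is a trigonometric polynomial $F$ together with integers
$q_j\ge0$ that bound its degree in $x_j$. We require that $\{j:q_j>0\}$ be a
finite interval containing $0$, and call its cardinality the \emph{length}.
Define
\[
 \cost(F)=\|F\|_\infty\prod_j(1+q_j/K_0)^3 .
\]
The \emph{jet} of $F$ is the collection of its values and first partial
derivatives on $\Omega$. By Bernstein's inequality,
$[F]_\Omega\le2\pi K_0\cost(F)$. Hence the jets of any countable family of
atoms with finite total cost are absolutely summable.

\medskip\noindent\textbf{Step 3: Reducing one variable.}
We claim that there is $K$ with the following property. If an atom $F$ has
$q_j>K$ for some $j$, then its jet is a countable sum of jets of atoms with
total cost at most $\frac12\cost(F)$.

For $u\in\T^d$, define
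\[
 I_uF=F|_{x_j=u}+\sum_{i=1}^d\frac{\sin2\pi(x_j^i-u^i)}{2\pi}\,
 \big(\partial_{x_j^i}F\big)\big|_{x_j=u}.
\]
This has degree at most one in $x_j$, and its other degrees are no larger than
those of $F$. Bernstein's inequality gives
\begin{equation}\label{eq:taylor}
 \|I_uF\|_\infty\le Cq_j\|F\|_\infty,\qquad
 \|I_uF-I_{u'}F\|_\infty\le Cq_j^2|u-u'|\,\|F\|_\infty .
\end{equation}
The function $I_uF-F$ and its first derivatives vanish where $x_j=u$. So they
are bounded by $C_F|x_j-u|$, where $C_F$ depends on $F$. For $\ell\ge0$, set
\[
 Q_\ell F=\sum_{\bb}\chi_\bb\,I_{u(\bb)}F,\qquad
 \chi_\bb(x)=\prod_{|i|\le\ell}\chi_{b_i}(x_{j+i}),
\]
where the sum is over all words indexed by $|i|\le\ell$. We have
$\sum_\bb\chi_\bb=1$, and $\sum_\bb|\partial\chi_\bb|\le C$ for every first
partial derivative $\partial$. If $\chi_\bb$ or $\partial\chi_\bb$ is nonzero
at $x$, then $x_{j+\cdot}$ follows $\bb$. Shift invariance and \eqref{eq:nodes}
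therefore give $[Q_\ell F-F]_\Omega\to0$.

Put $Q_{-1}F=0$. Summing the partition of unity over the two outer letters, and
using \eqref{eq:nodes} and \eqref{eq:taylor}, we get
\[
 Q_\ell F-Q_{\ell-1}F=\sum_\bb\chi_\bb H_\bb,\qquad
 \|H_\bb\|_\infty\le Cq_j^2\vartheta^\ell\|F\|_\infty .
\]
Here $H_\bb=I_{u(\bb)}F-I_{u(\bb^-)}F$, with the second term omitted if
$\ell=0$. Expanding the cutoffs expresses this difference as the sum over
$\mathbf s=(s_i)_{|i|\le\ell}$ of
\[
 F_{\ell,\mathbf s}=\sum_\bb H_\bb\prod_{|i|\le\ell}\chi_{b_i,s_i}(x_{j+i}),
 \qquad
 \|F_{\ell,\mathbf s}\|_\infty\le
 Cq_j^2\vartheta^\ell\|F\|_\infty\prod_{|i|\le\ell}w_{s_i}.
\]
Each $F_{\ell,\mathbf s}$ is an atom. Its degree bounds are obtained by first
replacing $q_j$ by $1$, and then adding $s_i$ at site $j+i$ for each
$|i|\le\ell$. The weight $(1+q/K_0)^3$ is submultiplicative in $q$, so
\eqref{eq:weights} gives
\[
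 \sum_{\ell,\mathbf s}\cost(F_{\ell,\mathbf s})
 \le\frac{Cq_j^2\cost(F)}{(1+q_j/K_0)^3}
 \sum_{\ell\ge0}\vartheta^{\ell-(2\ell+1)/4}
 \le\frac{C'K_0^3}{q_j}\cost(F).
\]
The claim follows with $K=\lceil2C'K_0^3\rceil$.

\medskip\noindent\textbf{Step 4: Iteration.}
Regard $G$ as an atom with $q_0=\dots=q_p=N$, so that
$\cost(G)\le(2N)^{3(p+1)}\|G\|_\infty$. In each round, retain the atoms whose
degree bounds are all at most $K$, and replace the others using Step 3. The
atoms created in round $i$ have total cost at most $2^{-i}\cost(G)$. Hence the
jet of $G$ is the sum of the jets of all retained atoms, and these have total
cost at most $2\cost(G)$.

Let $F$ be the sum of the retained atoms of length at most $m$. Then
$F\in\cP_{m,K}$ and $\|F\|_\infty\le2\cost(G)$. Every other retained atom $F'$
satisfies
\[
 [F']_\Omega\le2\pi K\|F'\|_\infty\le2\pi K(1+1/K_0)^{-3m}\cost(F').
\]
Summing this bound proves the lemma.
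\end{proof}

\section{Proofs of the analytical estimates in Section \ref{sec:smooth}}
\label{app:smooth}

\begin{proof}[Proof of Lemma \ref{lem:hyp}]
Along any finite orbit segment of $T_0$, the equations
$v_{j+1}-DT_0(x_j)v_j=g_j$ have the solution
\begin{equation}\label{eq:green}
 v_i=\sum_{j<i}DT_0^{i-j-1}P^sg_j-\sum_{j\ge i}(DT_0^{j+1-i})^{-1}P^ug_j,
\end{equation}
where the projections are taken at $x_{j+1}$. By (i),
$|v_i|\le C\sum_j\vartheta^{|i-j|}|g_j|$.

\medskip\noindent\textbf{Step 1: Expansiveness.}
Suppose that two orbits are $1/R'$-close for $|j|\le\ell$, and let $z_j\in\R^d$
be the smallest lift of their difference. For large $R'$,
\[
 z_{j+1}-DT_0(x_j)z_j=O(|z_j|^2).
\]
Thus $z$ equals \eqref{eq:green} for this right-hand side, plus the homogeneous
solution with boundary values $P^sz_{-\ell}$ and $P^uz_\ell$. It follows that
\[
 |z_i|\le C\vartheta^{\ell-|i|}
 +\frac C{R'}\sum_{|j|\le\ell}\vartheta^{|i-j|}|z_j| .
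\]
So $S=\max_{|i|\le\ell}\vartheta^{|i|/2}|z_i|$ satisfies
$S\le C\vartheta^{\ell/2}+CS/R'$. For large $R'$ this gives
$|z_0|\le R'\vartheta^{\ell/2}$.

\medskip\noindent\textbf{Step 2: Uniform surjectivity.}
By \eqref{eq:green} and Young's inequality, $DE_{T_0}$ has a uniformly bounded
right inverse on orbit segments of any length. Hence
$\|DE_{T_0}^\top\zeta\|\ge2c_0\|\zeta\|$ there, for some $c_0>0$. On an orbit
segment of $T\in\cU$, we have
\[
 (DE_T^\top\zeta)_j=\zeta_{j-1}-DT(x_j)^\top\zeta_j,
\]
where $\zeta$ is extended by zero.

Let $\phi(t)=\cos(\pi t/2)1_{|t|\le1}$ and $\phi_i(j)=\phi(j/\ell_0-i)$, so
that $\sum_i\phi_i^2=1$. On the support of $\phi_i$, the segment stays within
$C^{\ell_0}\epsilon_0$ of an orbit of $T_0$. If $\epsilon_0$ is small in terms
of $\ell_0$, then $\|DE_T^\top(\phi_i\zeta)\|\ge c_0\|\phi_i\zeta\|$. Also,
\[
 \big(DE_T^\top(\phi_i\zeta)\big)_j=\phi_i(j)(DE_T^\top\zeta)_j
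 +\big(\phi_i(j-1)-\phi_i(j)\big)\zeta_{j-1}.
\]
Squaring and summing over $i$ and $j$ gives
$c_0^2\|\zeta\|^2\le2\|DE_T^\top\zeta\|^2+C\ell_0^{-2}\|\zeta\|^2$. Choose
$\ell_0$ large, and then $\epsilon_0$ small. We also take $\epsilon_0$ so small
that every $T\in\cU$ is a local diffeomorphism. Then $T$ is surjective, and
every orbit segment extends to an element of $\Omega_T$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flow}]
Write $E_s=E_{T+sg}$ and $v_s=v_{T+sg,g}$ for small $s$. The map
$x\mapsto(x_{-L},E_s(x))$ is a triangular diffeomorphism of $(\T^d)^{2L+1}$
with Jacobian determinant one. Let $\rho_\epsilon$ be a smooth approximate
identity on $(\T^d)^{2L}$ whose support shrinks to zero. Then
$\rho_\epsilon(E_s(x))\,dx$ converges weakly to $\mu^L_{T+sg}$.

By \eqref{eq:velocity}, $\partial_sE_s=-DE_s\,v_s$. Hence
$\partial_s(\rho_\epsilon\circ E_s)=-v_s\cdot\nabla(\rho_\epsilon\circ E_s)$.
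For small $\epsilon$, integration by parts gives
\[
 \frac d{ds}\int F\,\rho_\epsilon(E_s)\,dx
 =\int\dv(Fv_s)\,\rho_\epsilon(E_s)\,dx .
\]
Integrating in $s$ and letting $\epsilon\to0$ proves \eqref{eq:response}. The
argument needs only that $F$ be $C^1$ near $\{E_T=0\}$.

On $\{E_T=0\}$, the matrices $DE_T$ and $(DE_TDE_T^\top)^{-1}$ have bounded
operator norms. So do their partial derivatives of order at most two, by Lemma
\ref{lem:hyp} and the $C^3$ bound on $T$. Each partial derivative of $v_{T,g}$
of order $i\le2$ therefore has norm at most $C\sqrt L\|g\|_{C^i}$. The
divergence has $d(2L+1)$ terms, which gives \eqref{eq:first}.

For \eqref{eq:second}, put $g'=T'-T$ and $H_s=\dv(Fv_{T+sg',g})$. This function
is jointly $C^1$ in $(s,x)$ near the orbit segments of $T+sg'$. By
\eqref{eq:response},
\[
 \frac d{ds}\mu^L_{T+sg'}(H_s)
 =\mu^L_{T+sg'}\big(\partial_sH_s+\dv(H_s\,v_{T+sg',g'})\big).
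\]
The matrix $\partial_sDE_{T+sg'}$ and its first partial derivatives have norms
at most $C\|g'\|_{C^2}$. With the preceding bounds, the integrand is at most
$CL^4\|F\|_{C^2}\|g\|_{C^2}\|g'\|_{C^2}$ in modulus. Integrate over
$s\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cond}]
Normalize $\|g\|_\infty=1$, and consider
\[
 G(x_0,x_1)=\frac1{2\pi}\sum_{i=1}^dg^i(x_0)\,
 \sin2\pi\big(x_1^i-T_0^i(x_0)\big).
\]
On orbits of $T_0+sg$, this equals $s\|g(x_0)\|^2+O(s^3)$. By Bernstein's
inequality, $|g|\ge1/2$ on a ball of radius $c/N$. Conditions (ii) and (iii)
then give, for large $N$,
\begin{equation}\label{eq:witness}
 D\mu^L_{T_0}(G)[g]=\int\|g(T_0^Lx)\|^2dx
 \ge\nu_{T_0}(\|g\|^2)-CN\vartheta^L\ge cN^{-R}.
\end{equation}

Let $N'=\lceil N^{R+6}\rceil$ and $G'=J_{N'}*G$. Since $\|G\|_{C^2}\le CN^2$,
we have $\|G-G'\|_{C^1}\le CN^{-R-4}$. Also $\|G'\|_\infty\le d$. Apply Lemma
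\ref{lem:degree} to $G'$ and $\Omega_{T_0}$. If $C_1$ is large, it gives
$F\in\cP_{m,K}$ with
\[
 \|F\|_\infty\le CN^{6(R+6)},\qquad [F-G]_{\Omega_{T_0}}\le CN^{-R-4}.
\]
By \eqref{eq:first}, $L\le N$ and $\|g\|_{C^1}\le CN$, we get
$|D\mu^L_{T_0}(F-G)[g]|\le CN^{-R-1}$. Combining this with \eqref{eq:witness},
the Cauchy--Schwarz inequality and Parseval's identity yields
\[
 \tfrac c2N^{-R}\le|D\mu^L_{T_0}(F)[g]|\le\|F\|_\infty\|D\cM(T_0)[g]\|
\]
for large $N$. This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

We use maps $T(x)=h(2h^{-1}(x))$, where $h$ is a diffeomorphism of $\T^d$ that
is close to the identity in $C^k$. Their stationary orbits are $X_j=h(2^jU)$
with $U$ uniform. The doubling map satisfies Definition \ref{def:class} with
$\vartheta=1/2$. Conjugation by $h$ changes $R$ by a bounded factor, so all
these maps lie in $\cH_k(B)$.

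By Le Cam's two-point method \cite[Chapter 2]{Tsy}, it suffices to find two
such maps whose distance has the stated order, and whose data laws have
Kullback--Leibler divergence at most $1/2$. Below, $c_0>0$ is a sufficiently
small constant depending on $d,k,\sigma$.

\medskip\noindent\textbf{Step 1: The case $\sigma^2<3$.}
Let $r=n^{-1/(2k+d)}$ and $w(x)=c_0r^k\psi(x/r)$, where $\psi$ is a fixed
nonzero smooth vector field with compact support. Compare $h=\mathrm{id}$ with
$h=\mathrm{id}+w$. Since $T(h(u))-2h(u)=w(2u)-2w(u)$, the two maps are at
distance at least $\|w\|_\infty$. Revealing $U$ and the unwrapped observations
bounds the divergence by
\[
 \frac n{2\sigma^2}\int\|w\|^2\le Cc_0^2/\sigma^2 .
\]
This proves the claim, because $d\ge(1+\sigma^2)/4$.

From now on let $\sigma^2\ge3$. We perturb only the first coordinate. The other
coordinates are then independent of it and have a fixed law, so we may assume
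$d=1$.

\medskip\noindent\textbf{Step 2: Choice of two frequencies.}
Let $\ell$ be large. Call an integer \emph{sparse} if it is a sum of at most
$\ell/20$ terms $\pm2^j$ with $j\ge0$. Call an integer
$\zeta\in[2^\ell,2^{\ell+1})$ \emph{bad} if $S+\zeta S'=0$ for some sparse
$S,S'$ with $S'\ne0$.

A shortest representation of a nonzero integer by terms $\pm2^j$ has distinct
exponents, and the least of them is its $2$-adic valuation. We may thus divide
$S$ and $S'$ by a common power of two and assume that $S'$ is odd. Then $\zeta$
is determined by the residues of $S$ and $S'$ modulo $2^\ell$. Each residue
takes at most
\[
 \sum_{i\le\ell/20}\binom\ell i2^i\le2^{0.34\ell}
\]
values. Hence at most $2^{0.68\ell}$ integers are bad. Fix distinct
$\xi,\xi'\in[2^\ell,2^{\ell+1})$ that are not bad.

For $\zeta\in\{\xi,\xi'\}$, let $T_\zeta$ correspond to
\[
 h_\zeta(u)=u+\delta\sin2\pi\zeta u,\qquad \delta=c_02^{-\ell k}.
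\]
Orthogonality gives $\Delta:=\|h_\xi-h_{\xi'}\|_\infty\ge\delta$. Let $u$ be a
point where this maximum is attained. On lifts, we have $DT_\xi\ge3/2$ and
$|T_\xi(h_\xi u)-T_{\xi'}(h_{\xi'}u)|\le\Delta$. Therefore
\begin{equation}\label{eq:sep}
 \|T_\xi-T_{\xi'}\|_\infty\ge\tfrac32\Delta-\Delta\ge\delta/2 .
\end{equation}

\medskip\noindent\textbf{Step 3: Expansion of the likelihood.}
By the Jacobi--Anger formula, the density of $h_\zeta(u)+\sigma\varepsilon$
modulo one is
\[
 y\mapsto\sum_{a,b\in\Z}\kappa(a,b)\,e\big(ay-(a+\zeta b)u\big),\qquad
 \kappa(a,b)=e^{-2\pi^2\sigma^2a^2}\mathsf J_b(2\pi a\delta).
\]
The Bessel functions satisfy $|\mathsf J_b(z)|\le(|z|/2)^{|b|}/|b|!$ for real
$z$. In particular $\kappa(0,b)=0$ for $b\ne0$, while $\kappa(0,0)=1$.

A word $(a_j,b_j)_{0\le j<s}$ is \emph{$\zeta$-closed} if
$\sum_j(a_j+\zeta b_j)2^j=0$. It is \emph{$\zeta$-prime} if, in addition, no
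shorter nonempty prefix is $\zeta$-closed. Its weight at position $i$ is
$\prod_j\kappa(a_j,b_j)e(a_jy_{i+j})$.

Let $p_i^\zeta>0$ be the density of $(Y_i,\dots,Y_n)$, with $p^\zeta_{n+1}=1$.
Integrating over $U$ shows that $p_i^\zeta$ is the sum of the weights of all
closed words of length $n-i+1$. Let $W^\zeta_{i,s}$ be the sum of the weights
of the primes of length $s$, excluding the one-letter word $(0,0)$. Splitting
off the shortest closed prefix gives
\[
 p_i^\zeta=p_{i+1}^\zeta+\sum_{s=1}^{n-i+1}W^\zeta_{i,s}\,p^\zeta_{i+s}.
\]
The conditional densities $\rho_i^\zeta=p_i^\zeta/p_{i+1}^\zeta$ thus satisfy
\begin{equation}\label{eq:ratio}
 \rho_i^\zeta=1+\sum_{s=1}^{n-i+1}
 \frac{W^\zeta_{i,s}}{\rho^\zeta_{i+1}\cdots\rho^\zeta_{i+s-1}} .
\end{equation}

\medskip\noindent\textbf{Step 4: Bounds on the weights.}
Consider a prime of length $s$, and put $c_j=a_j+\zeta b_j$. For $1\le i<s$,
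the number $r_i=2^{-i}\sum_{j<i}c_j2^j$ is a nonzero integer. We have
$r_{i+1}=(r_i+c_i)/2$, so $|r_{i+1}|\le|r_i|(1+|c_i|)/2$ for $i\ge1$. Also
$|r_1|=|a_0+\zeta b_0|/2$. Multiplying these bounds gives
\begin{equation}\label{eq:length}
 2^{s-1}\le\prod_{j<s}\big(1+|a_j+\zeta b_j|\big).
\end{equation}
Define, with $0^0=1$,
\[
 \bar\kappa(a,b)=e^{-\pi^2\sigma^2|a|}\frac{(|a|2^{-\ell-1})^{|b|}}{|b|!},
 \qquad \tau=\pi e^{\pi^2\sigma^2}2^{\ell+1}\delta .
\]
For large $\ell$ we have $\tau\le1$, and
\begin{equation}\label{eq:tilt}
 |\kappa(a,b)|\le\bar\kappa(a,b)\,e^{-\pi^2\sigma^2(|a|+|b|)}\,\tau^{|b|}.
\end{equation}
Since $1+|a+\zeta b|\le2^{|a|}2^{(\ell+1)|b|}$,
\[
 \sum_{(a,b)\ne(0,0)}\bar\kappa(a,b)\big(1+|a+\zeta b|\big)
 \le4\sum_{a\ge1}\big(2e^{1-\pi^2}\big)^a<\frac1{500}.
\]
The first letter of a prime counted in $W^\zeta_{i,s}$ is nonzero. By
\eqref{eq:length}, the sum of $\prod_j\bar\kappa(a_j,b_j)$ over these primes is
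therefore at most
\[
 \omega_s=(0.501)^{s-1}/500 .
\]
In particular, $|W^\zeta_{i,s}|\le\omega_s$.

Now suppose that a word is prime for exactly one of $\xi$ and $\xi'$. Then one
of its prefixes, possibly the whole word, is closed for exactly one of them.
For that prefix, $\sum_jb_j2^j\ne0$. Neither frequency is bad, so the word has
$\sum_j(|a_j|+|b_j|)>\ell/20$, and some $b_j$ is nonzero. The weight of a word
does not depend on $\zeta$. Hence all other words cancel in the difference, and
\eqref{eq:tilt} gives
\[
 |W^\xi_{i,s}-W^{\xi'}_{i,s}|\le2\gamma\omega_s,\qquad
 \gamma=\tau e^{-\pi^2\sigma^2\ell/20}.
\]

\medskip\noindent\textbf{Step 5: The divergence.}
We have $\sum_s\omega_s(0.9)^{1-s}<0.1$. Backward induction in \eqref{eq:ratio}
thus gives $|\rho_i^\zeta-1|\le0.1$ for all $i$. Let
$\Theta=\max_i\|\rho_i^\xi-\rho_i^{\xi'}\|_\infty$. Subtracting the two
recursions, we obtain
\[
 \Theta\le2\gamma\sum_s\omega_s(0.9)^{1-s}
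 +\Theta\sum_s(s-1)\omega_s(0.9)^{-s}\le\frac\gamma2+\frac\Theta2 .
\]
So $\Theta\le\gamma$. Use the chain rule, and bound each conditional divergence
by the $\chi^2$ divergence. Since $\pi^2/10>\log2$, this gives
\[
 \mathrm{KL}\big(P^n_{T_\xi}\,\|\,P^n_{T_{\xi'}}\big)\le2n\gamma^2
 \le C_\sigma c_0^2\,n\,2^{-\ell(2k-2+\sigma^2)} .
\]
Take the least $\ell$ with $2^{\ell(2k-2+\sigma^2)}\ge n$. For small $c_0$, the
divergence is at most $1/2$. By \eqref{eq:sep}, the maps are at distance at
least $cn^{-k/(2k+\sigma^2-2)}$. Finally, $\sigma^2-2\ge(1+\sigma^2)/4$ when
$\sigma^2\ge3$, which completes the proof. \qed

\end{document}
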